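\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\C{\mathbb C}
\def\Q{\mathbb Q}
\def\F{\mathcal F}
\def\e{\mathbf e}
\def\eps{\epsilon}
\def\htop{\mathrm{h_{top}}}
\def\mmdim{\underline{\mathrm{mdim}}_{\mathrm M}}
\DeclareMathOperator{\mdim}{mdim}
\DeclareMathOperator{\Widim}{Widim}
\DeclareMathOperator{\ocap}{ocap}
\DeclareMathOperator{\fr}{fr}
\DeclareMathOperator{\dist}{dist}

\subjclass[2020]{Primary: 37B40. Secondary: 54F45, 55M20.}
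\keywords{Topological flows, small flow boundary property, small entropy factors, mean dimension, metric mean dimension, marker property.}

\begin{document}

\title[Small Entropy Factors of Flows \& SFBP]{Small Entropy Factors of Flows and the Small Flow Boundary Property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a topological flow with the small flow boundary property (SFBP) has mean dimension zero, and that its points are separated by flow factors of arbitrarily small topological entropy. This answers two questions of Downarowicz, Gutman and Liu. The same holds for all finite-dimensional flows.

More generally, a flow is an inverse limit of finite entropy flows exactly when it has mean dimension zero and a weak form of the marker property, and it then has small entropy factors. It follows that every system of finite entropy has factors of all smaller entropies.

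Finally, we construct an aperiodic system of mean dimension zero which is not an inverse limit of finite entropy systems and has positive metric mean dimension for every metric. This disproves two conjectures of Gutman, Lindenstrauss and Tsukamoto.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Shub and Weiss (\cite{SW91}) asked whether topological entropy can always be lowered by passing to a nontrivial factor. Lindenstrauss (\cite{L95}) showed that this is possible for finite-dimensional systems, but not in general, and he later tied the problem to mean dimension (\cite{L99}). An inverse limit of finite entropy systems has mean dimension zero. Conversely, a system of mean dimension zero with the marker property has the \textit{small boundary property} (SBP), and is therefore such an inverse limit. Gutman, Lindenstrauss and Tsukamoto (\cite[Section 1.3]{GLT}) conjectured that markers are not needed for the equivalence of zero mean dimension with being such an inverse limit. They also conjectured that every system carries a metric whose metric mean dimension equals the mean dimension.

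For fixed-point free flows, the counterpart of SBP is Burguet's \textit{small flow boundary property} (SFBP) (\cite{Bur}). Downarowicz, Gutman and Liu (\cite{DGL}) proved that a flow with SFBP has mean dimension zero if one of its time-discretizations is aperiodic. They also proved that the points of such a flow, with or without that assumption, are separated by factors of the time-$\tau$ map which have small entropy for the images of flow-invariant measures. They left open whether SFBP alone forces mean dimension zero, and whether there are factors of the flow itself with small topological entropy (\cite[Sections 1 and 5]{DGL}). Both answers are positive.

\begin{maintheorem}\label{A}
Let $(X,\R)$ be a topological flow which has SFBP or is finite-dimensional. Then
\begin{enumerate}
\item $\mdim(X,\R)=0$;
\item for every $\delta>0$ and all distinct $w,w'\in X$ there is a factor map of flows $\pi:(X,\R)\to(Y,\R)$ with $\pi(w)\ne\pi(w')$ and $\htop(Y,\R)<\delta$;
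\item $(X,\R)$ is an inverse limit of finite entropy flows.
\end{enumerate}
\end{maintheorem}

Nothing is assumed about periodic orbits, and in the finite-dimensional case fixed points are allowed. The map $\pi$ is a factor map for all time-$\tau$ maps at once, and its flow-generated entropy in the sense of \cite{DGL} is at most $|\tau|\delta$. Thus Theorem \ref{A} contains the second and third main theorems of that paper.

We deduce it from a characterization valid for all flows. A flow has the \textit{entropic marker property} (EMP) if, roughly, there are rarely visited open sets such that the orbits which avoid them carry little entropy (Definition \ref{def:EMP}).

\begin{maintheorem}\label{B}
For any topological flow $(X,\R)$ the following are equivalent:
\begin{enumerate}
\item flow factors of arbitrarily small topological entropy separate the points of $X$, as in Theorem \ref{A}(2);
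\item $(X,\R)$ is an inverse limit of finite entropy flows;
\item $\mmdim(X,\R,d)=0$ for some compatible metric $d$;
\item $\mdim(X,\R)=0$ and $(X,\R)$ has EMP.
\end{enumerate}
If they hold, then for every factor $Y$ of $X$ and every $c\in[\htop(Y),\htop(X)]$ there is an intermediate factor of entropy exactly $c$.
\end{maintheorem}

Applied to suspensions, this answers the question of Shub and Weiss for all homeomorphisms of finite entropy. To our knowledge, earlier results required finite dimension (\cite{L95}) or a hypothesis such as SBP or the marker property (\cite{L99,GLT}).

\begin{cor}\label{cor:Z}
Let $(X,T)$ have finite entropy, or be an inverse limit of finite entropy systems. Then factors of arbitrarily small entropy separate its points, and every $c\in[0,\htop(X,T)]$ is the entropy of a factor.
\end{cor}

One would like to delete EMP from Theorem \ref{B}(4). This is the flow version of the conjectures above, and it is false.

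\begin{maintheorem}\label{C}
For every $C>0$ there is an aperiodic system $(X,T)$ with $\mdim(X,T)=0$ such that every fixed-point free factor $(Y,T)$, including $X$ itself, satisfies
\[
\mmdim(Y,T,d)\ge C\quad\text{for every compatible metric }d.
\]
In particular, $(X,T)$ is not an inverse limit of finite entropy systems. Its suspension is an aperiodic flow of mean dimension zero which is not an inverse limit of finite entropy flows.
\end{maintheorem}

This disproves both conjectures and gives a negative answer to \cite[Problem 1.6]{LT}. On the positive side, Gutman, Pessil and Wang (\cite{GPW}) recently obtained the double variational principle of \cite{LT} for systems whose mean dimension equals Meyerovitch's dynamical dimension (\cite{Mey}).

Several earlier ideas enter the proofs. In Section \ref{sec:lower} we modify a function along orbits by means of a level function, as in \cite{L99}. The random thresholds of Sections \ref{sec:markers} and \ref{sec:example} adapt the proof of \cite[Theorem 4.2]{LW}; here they are applied to Fourier coefficients. The greedy selection of markers is classical (compare \cite{Gut} and \cite[Appendix A]{DGL}). The use of the $\Z_p$-index of periodic points is due to Tsukamoto, Tsutaya and Yoshinaga (\cite{TTY}), who employed it to obstruct the marker property, and it was developed in \cite{Shi,ST}. The first aperiodic systems of mean dimension zero without markers were found by Dranishnikov and Levin (\cite{DL}). Those examples are isometric, so they have entropy zero.

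\section{Preliminaries}

\subsection{Dynamical systems}
All phase spaces are compact and metrizable. A \textbf{system} $(X,T)$ is given by a homeomorphism, and a \textbf{flow} $(X,\R)$ by a continuous action $(t,x)\mapsto tx$. For $I\subset\R$ and $A\subset X$ we write $IA=\{ta:t\in I,\ a\in A\}$. The \textbf{join} of finitely many factors is the image of $X$ in their product. Its entropy is at most the sum of their entropies. The entropy of an inverse limit is the supremum of the entropies of its terms.

The \textbf{orbit capacity} of a set $D$ in a system is
\[
\ocap(D)=\lim_{n\to\infty}\frac1n\max_{x}\#\{0\le i<n:T^ix\in D\}.
\]
If $D$ is closed, this is the maximum of $\mu(D)$ over invariant probability measures, and also the infimum of the capacities of the open neighborhoods of $D$ (\cite{SW91,L99}). A Borel subset of a flow is \textbf{null} if it has measure zero for all flow-invariant probability measures.

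\begin{lem}\label{lem:null}
A closed set contained in a forward invariant null set $E$ has orbit capacity zero for every time-$\tau$ map, $\tau>0$.
\end{lem}
\begin{proof}
If $\nu$ is invariant under the time-$\tau$ map, then $\frac1\tau\int_0^\tau t_*\nu\,dt$ is flow-invariant. Since $t_*\nu(E)\ge\nu(E)$ for $t\ge0$, we get $\nu(E)=0$.
\end{proof}

\subsection{Mean dimension and metric mean dimension}
Given a compatible metric $d$, put $d_L(x,x')=\max_{0\le t\le L}d(tx,tx')$ for a flow and $d_L(x,x')=\max_{0\le i<L}d(T^ix,T^ix')$ for a system. Let $\Widim_\eps(X,d)$ be the least $k$ for which $X$ has a finite open cover of multiplicity at most $k+1$ by sets of diameter less than $\eps$. Equivalently, it is the least dimension of a compact metrizable space to which $X$ maps with fibers of diameter less than $\eps$. Let $h_d(\eps)$ be the exponential growth rate in $L$ of the least number of open sets of $d_L$-diameter less than $\eps$ that cover $X$. Then $\htop=\sup_\eps h_d(\eps)$. The \textbf{mean dimension} and the \textbf{lower metric mean dimension} are
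\[
\mdim=\lim_{\eps\to0}\lim_{L\to\infty}\frac{\Widim_\eps(X,d_L)}L,
\qquad
\mmdim=\liminf_{\eps\to0}\frac{h_d(\eps)}{\log(1/\eps)}.
\]
By \cite[Theorem 4.2]{LW}, $\mdim\le\mmdim$. For a flow, apply that theorem to the time-one map with the metric $d_1$.

\subsection{Entropy of a function}
Let $(X,\R)$ be a flow and $\F=C(X,[0,1])$, with the uniform norm. For $f\in\F$ put $f_x(t)=f(tx)$. A \textbf{word} of length $L$ is a Borel function $v:[0,L]\to[0,1]$. It is \textbf{$\eps$-close} to $f_x$ if $\sup_{[0,L]}|f_x-v|<\eps$, and \textbf{$\eps$-close in mean} if $\int_0^L|f_x-v|<\eps L$. Both conditions are open in $x$.

For $A\subset X$, let $S(f,A,L,\eps)$ be the least number of words of length $L$ such that every $f_x$, $x\in A$, is $\eps$-close to one of them. Define $\bar S(f,A,L,\eps)$ in the same way with closeness in mean. If $A$ is forward invariant, both numbers are submultiplicative in $L$. Hence the limits
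\begin{align*}
H(f,\eps)&=\lim_{L\to\infty}\tfrac1L\log S(f,X,L,\eps),\\
\bar H(f,A,\eps)&=\lim_{L\to\infty}\tfrac1L\log\bar S(f,A,L,\eps)
\end{align*}
exist and are infima over $L$. We set $\bar H(f,\emptyset,\eps)=0$. Clearly
\begin{equation}\label{eq:perturb}
H(g,\eps+\|f-g\|)\le H(f,\eps),
\end{equation}
and likewise for $\bar H$. The set $X_f=\{f_x:x\in X\}$, with the compact-open topology and the translation flow, is a factor of $X$, and
\begin{equation}\label{eq:hull}
\htop(X_f,\R)=\sup_{\eps>0}H(f,\eps).
\end{equation}

\begin{lem}\label{lem:carried}
Let $A\subset A'$ be closed, with $A$ invariant, $A'$ forward invariant and $A'\setminus A$ null. Then $\bar H(f,A',2\eta)\le\bar H(f,A,\eta)$.
\end{lem}
\begin{proof}
Fix $L$ and a family of words realizing $\bar S(f,A,L,\eta)$. The points $x$ for which $f_x$ is $\eta$-close in mean to one of these words form an open set $O\supset A$. By Lemma \ref{lem:null}, $A'\setminus O$ has capacity zero for the time-$L$ map. So for large $n$, every $f_x$ with $x\in A'$ is $2\eta$-close in mean to a concatenation of $n$ of the words.
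\end{proof}

For $0<\sigma\le1$ write $g^\sigma(x)=\frac1\sigma\int_0^\sigma g(tx)\,dt$, and similarly for functions of a real variable.

\begin{lem}\label{lem:smooth}
Given $\sigma,\eps,\delta>0$, every sufficiently small $\eta>0$ satisfies
\[
H(g^\sigma,\eps)\le\bar H(g,X,\eta)+\delta\quad\text{for all }g\in\F.
\]
\end{lem}
\begin{proof}
The functions $(g^\sigma)_x$ are $1/\sigma$-Lipschitz. Fix $Q$ words such that every $1/\sigma$-Lipschitz word of length one is $\eps$-close to one of them. Suppose $v$ has length $n+1$ and is $\eta$-close in mean to $g_x$. Put $\beta=2\eta/(\sigma\eps)$. Then $\int_i^{i+2}|g_x-v|\ge\sigma\eps$ for at most $\beta(n+1)$ indices $0\le i<n$. For all other $i$ we have $|(g^\sigma)_x-v^\sigma|<\eps$ on $[i,i+1]$. Therefore
\[
S(g^\sigma,X,n,\eps)\le\bar S(g,X,n+1,\eta)\sum_{j\le\beta(n+1)}\binom njQ^j .
\]
The growth rate of the sum tends to zero with $\beta$.
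\end{proof}

\subsection{The entropic marker property}
The \textbf{frequency} of a set $A\subset X$ is
\[
\fr(A)=\lim_{n\to\infty}\frac1n\max_x\#\{0\le i<n:[i,i+1]x\cap A\ne\emptyset\}.
\]
This is the capacity of $[-1,0]A$ for the time-one map. So it is finitely subadditive, and the frequency of a closed set is the infimum of the frequencies of its open neighborhoods. For open $W$, let
\[
Z(W)=X\setminus\R W
\]
be the closed invariant set of orbits avoiding $W$.

\begin{defn}\label{def:EMP}
A flow has the \textbf{entropic marker property} (EMP) if for every $f\in\F$ and $\eta>0$ there is an open set $W$ with
\[
\fr(W)<\eta\quad\text{and}\quad\bar H(f,Z(W),\eta)<\eta .
\]
\end{defn}

\subsection{A rounding lemma}
The next general position statement is used twice, first with the trivial group and later with $\Z_p=\Z/p\Z$.

\begin{lem}\label{lem:round}
Let a finite group $G$ act on $X$, and let $\mathcal V$ be a $G$-invariant finite open cover of multiplicity at most $k+1$ with $gV\cap V=\emptyset$ for $V\in\mathcal V$ and $g\ne1$. For any finite set $\Lambda$ there are continuous partitions of unity $\phi^\lambda=(\phi^\lambda_V)_{V\in\mathcal V}$, $\lambda\in\Lambda$, with $\phi^\lambda_V=0$ off $V$ and with the following property. For each $x$, there are at most $k$ pairs $(\lambda,g)$ for which the vector $\phi^\lambda(gx)$ has more than one nonzero entry.
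\end{lem}
\begin{proof}
Take a partition of unity with $\psi_V=0$ off $V$ and $\psi_{gV}(gx)=\psi_V(x)$. Choose numbers $c_{\lambda,V}>0$ whose logarithms are linearly independent over $\Q$. Choose $\tau>0$ so that every nonempty signed sum of distinct such logarithms has modulus greater than $(k+1)\tau$. Let $\phi^\lambda$ be the normalization of the nonzero vector
\[
\Big(\big(c_{\lambda,V}\psi_V-e^{-\tau}\max_{V'}c_{\lambda,V'}\psi_{V'}\big)^+\Big)_{V\in\mathcal V}.
\]
If $\phi^\lambda(gx)$ has two nonzero entries, there are distinct $V,V'\ni x$ with
\[
\big|\log\big(c_{\lambda,gV}\psi_V(x)\big)-\log\big(c_{\lambda,gV'}\psi_{V'}(x)\big)\big|<\tau .
\]
Join $V$ to $V'$ by an edge labelled $(\lambda,g)$. If there are $k+1$ such pairs, the resulting multigraph on at most $k+1$ vertices has a cycle, of length at most $k+1$. Add the differences along this cycle. The terms $\log\psi_V(x)$ cancel, leaving a signed sum of numbers $\log c_{\lambda,gV}$ of modulus less than $(k+1)\tau$. Its indices are distinct, because $gV=g'V'$ with $x\in V\cap V'$ forces $g=g'$ and $V=V'$. This contradicts the choice of $\tau$.
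\end{proof}

\section{Small entropy factors}\label{sec:lower}

In this section we prove the implication (4)$\Rightarrow$(1) of Theorem \ref{B}. We start from a function with small entropy at one scale and perturb it so that the same bound holds at finer and finer scales.

\subsection{A separating function}

\begin{lem}\label{lem:start}
In any flow, given $w\ne w'$ and $\eps,\delta>0$, there is $f\in\F$ with $f(w)=1$, $f(w')=0$ and $H(f,\eps)<\delta$.
\end{lem}
\begin{proof}
Fix $\phi\in\F$ with $\phi(w)=1$ and $\phi(w')=0$. For $R\ge1$ choose $b\in\F$ with $b(w)=1$ such that $b(y)>0$ implies $|\phi(ty)-\phi(tw)|<\eps/3$ for $|t|\le2R$. Put
\[
\psi(x)=\sup_{s\in\R}\big(b(sx)-|s|/R\big),\qquad f=\phi\psi .
\]
Only $|s|\le R$ matters in the supremum. Thus $\psi\in\F$, $\psi(w)=1$, and each $\psi_x$ is $1/R$-Lipschitz. So $S(\psi,X,R,\eps/3)$ is bounded independently of $R$.

If $\psi_x$ does not vanish identically on $[0,R]$, then $b(sx)>0$ for some $s\in[-R,2R]$. In that case $\phi_x$ is $\eps/3$-close to $\phi_w(\cdot-s)$ on $[0,R]$. With a further error of $\eps/3$, we may round $s$ to a grid whose mesh does not depend on $R$. Hence $S(f,X,R,\eps)=O(R)$, and $H(f,\eps)<\delta$ for large $R$.
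\end{proof}

\subsection{Approximation with an external clock}

\begin{lem}\label{lem:clock}
Suppose $\mdim(X,\R)=0$. Let $f\in\F$, let $\eps>0$ and $0<\eta<1$, and put $h=H(f,\eps)$. There are a continuous function $\Phi:X\times\R\to[0,1]$, an integer $B\ge2$ and a set $\mathcal A$ of words of length $B$ such that
\begin{enumerate}
\item $|\Phi(x,s)-f(x)|\le2\eps$ for all $x,s$;
\item $|\mathcal A|+1\le e^{(h+2\eta)B}$;
\item every function $t\mapsto\Phi(tx,s+t)$ is $4\eta$-close in mean to a word of $\mathcal A$.
\end{enumerate}
\end{lem}
\begin{proof}
For some $N$ there is a set $\mathcal C$ of at most $e^{(h+\eta)N}$ words of the form $f_y|_{[0,N]}$ such that the open sets
\[
U_v=\{x:f_x\text{ is $2\eps$-close to }v\},\qquad v\in\mathcal C,
\]
cover $X$. Let $\rho$ be a Lebesgue number of this cover. As $\mdim=0$, there are $n$ and an open cover $\mathcal V$ of multiplicity at most $\eta n+1$ by sets of $d_{nN}$-diameter less than $\rho$. For $V\in\mathcal V$ and $0\le i<n$, choose $v_{i,V}\in\mathcal C$ with $(iN)V\subset U_{v_{i,V}}$. Let $\phi^0,\dots,\phi^{n-1}$ be given by Lemma \ref{lem:round} for the trivial group.

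Take a continuous $\beta:[0,N]\to[0,1]$ which vanishes at the endpoints and equals $1$ outside a set of measure $\eta N$. Put $M=nN$. For $t=iN+u$ with $0\le i<n$ and $u\in[0,N]$, define
\[
\Psi(y,t)=\beta(u)\sum_{V}\phi^i_V(y)\,v_{i,V}(u)+(1-\beta(u))f(ty).
\]
This function is continuous on $X\times[0,M]$. It differs from $f(ty)$ by at most $2\eps$, and equals $f(ty)$ for $t=0$ and $t=M$. For each $y$, at most $\eta n$ of the vectors $\phi^i(y)$ have more than one nonzero entry. So outside a set of measure $2\eta M$, the function $\Psi(y,\cdot)$ is a concatenation of words from $\mathcal C$.

Set $\Phi(x,s)=\Psi((-s)x,s)$ for $s\in[0,M]$. This equals $f(x)$ at both ends, so it extends to a continuous function that is $M$-periodic in $s$ and satisfies (1). Each function $t\mapsto\Phi(tx,s+t)$ is a translate of a concatenation of functions $\Psi(y,\cdot)$. On $[0,B]$, outside a set of measure $2\eta(B+2M)$, it therefore equals $c(a+\cdot)$. Here $a\in[0,N)$ and $c$ is a concatenation of at most $B/N+2$ words from $\mathcal C$.

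The words of $\mathcal C$ are continuous and finite in number. Hence, with a mean error less than $\eta$, we can round $a$ to a finite set independent of $B$. This leaves $O(|\mathcal C|^{B/N})$ words, and (2) and (3) hold for large $B$.
\end{proof}

\subsection{Passing to a finer scale}
We now replace the clock $s$ by a function on $X$.

\begin{prop}\label{prop:finer}
Suppose that $\mdim(X,\R)=0$ and that the flow has EMP. For all $f\in\F$ and $\eps,\eps',\delta>0$ there is $f'\in\F$ with
\[
\|f'-f\|\le3\eps,\qquad H(f',\eps')\le H(f,\eps)+\delta .
\]
\end{prop}
\begin{proof}
Put $h=H(f,\eps)$ and choose $\sigma$ with $\|f^\sigma-f\|\le\eps$. By Lemma \ref{lem:smooth}, it suffices to find, for each small $\eta>0$, a function $g\in\F$ with
\begin{equation}\label{eq:goal}
\|g-f\|\le2\eps,\qquad\bar H(g,X,10\eta)\le h+3\eta,
\end{equation}
since we may then take $f'=g^\sigma$. Let $\Phi,B,\mathcal A$ be as in Lemma \ref{lem:clock}. By EMP there is an open $W$ with $\fr(W)<\eta/B$ and $\bar H(f,Z(W),\eta)<\eta$.

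\smallskip\noindent\textit{Definition of $g$.}
Let $Z^+=\{x:[0,\infty)x\cap W=\emptyset\}$. This set is closed and forward invariant. Moreover $Z(W)=\bigcap_{n\ge0}nZ^+$, so $Z^+\setminus Z(W)$ is null. By Lemma \ref{lem:carried}, $\bar H(f,Z^+,2\eta)<\eta$. Hence there are a multiple $B'$ of $B$ and a set $\mathcal A'$ of words of length $B'$, with $1+B'|\mathcal A'|\le e^{\eta B'}$, such that the open set
\[
O=\{x:f_x\text{ is $2\eta$-close in mean to a word of }\mathcal A'\}
\]
contains $Z^+$. By compactness there are $R>0$ and a compact $K\subset W$ such that $[0,R]x$ meets $K$ for every $x\notin O$.

Choose a continuous $r:X\to[0,R+2]$ equal to $0$ on $K$ and to $R+2$ off $W$, and put
\[
\ell(x)=\inf_{s\ge0}\big(s+r(sx)\big).
\]
Only $s\le R+2$ matters, so $\ell$ is continuous. Also $\ell\le R$ off $O$. If $[a,b]x$ misses $W$, then
\begin{equation}\label{eq:level}
\ell(tx)=\min\{R+2,\ \ell(bx)+b-t\}\qquad(a\le t\le b).
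\end{equation}
Let $\chi:\R\to[0,1]$ be continuous, equal to $1$ up to $R$ and to $0$ from $R+1$ on. Define
\[
g(x)=\chi(\ell(x))\,\Phi(x,-\ell(x))+\big(1-\chi(\ell(x))\big)f(x).
\]
Then $g\in\F$ and $\|g-f\|\le2\eps$.

\smallskip\noindent\textit{The entropy estimate.}
Fix $x$ and a large multiple $L=mB$ of $B'$. Cut $[0,L]$ into $m$ closed blocks of length $B$. Call a block $I$ free if $Ix$ misses $W$. At most $\eta m$ blocks are not free, so there are at most $\eta m+1$ maximal runs of free blocks. By \eqref{eq:level}, each run has at most two blocks on which $\ell(tx)$ takes a value in $[R,R+1]$. Thus all but $3\eta m+2$ blocks are free and of one of two types.

On a block of the first type, $\ell(tx)<R$ throughout. There $g(tx)=\Phi(tx,s+t)$ for a constant $s$, so $g_x$ is $4\eta$-close in mean to a word of $\mathcal A$. On a block of the second type, $\ell(tx)>R+1$ throughout. There $g_x=f_x$ and $tx\in O$.

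For each block, record either its word in $\mathcal A$, if it is of the first type, or a blank. Next cut $[0,L]$ into intervals of length $B'$. For each interval containing a block of the second type, record the starting time $t_0$ of the first such block, together with a word of $\mathcal A'$ which is $2\eta$-close in mean to $f_{t_0x}$. Use this word on all blank blocks of the interval from $t_0$ on, and use $0$ on the remaining blank blocks.

This defines a word of length $L$ whose $L^1$-distance from $g_x$ is at most
\[
4\eta L+2\eta L+(3\eta m+2)B<10\eta L .
\]
The number of possible records is at most
\[
(|\mathcal A|+1)^{L/B}(1+B'|\mathcal A'|)^{L/B'}\le e^{(h+3\eta)L}.
\]
This proves \eqref{eq:goal}.
\end{proof}

\begin{thm}\label{thm:lower}
If a flow has mean dimension zero and EMP, then flow factors of arbitrarily small topological entropy separate its points.
\end{thm}
\begin{proof}
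Fix $w\ne w'$ and $\delta>0$, and put $\eps_n=2^{-n}/20$. Lemma \ref{lem:start} gives $f_0$ with $f_0(w)=1$, $f_0(w')=0$ and $H(f_0,\eps_0)<\delta/2$. Proposition \ref{prop:finer} gives, inductively, functions $f_n$ with
\[
\|f_{n+1}-f_n\|\le3\eps_n,\qquad H(f_n,\eps_n)<\delta/2 .
\]
They converge to some $f\in\F$ with $\|f-f_n\|\le6\eps_n$. In particular $f(w)\ge0.7$ and $f(w')\le0.3$. By \eqref{eq:perturb}, $H(f,7\eps_n)<\delta/2$ for all $n$. By \eqref{eq:hull}, $X_f$ is the required factor.
\end{proof}

\section{Markers from finite entropy}\label{sec:markers}

We turn to the necessity of EMP. An orbit of high complexity has many large local Fourier coefficients. The product of one of them with the conjugate of a nearby one rotates slowly, and so defines a cross-section with long return times. An entropy bound allows us to select among these cross-sections with few ties.

\begin{prop}\label{prop:markers}
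Let $f\in\F$ satisfy
\[
\liminf_{\eps\to0}\frac{H(f,\eps)}{\log(1/\eps)}=0 .
\]
Then for every $\eta\in(0,1)$ there is an open $W$ with $\fr(W)<\eta$ and $\bar H(f,Z(W),\eta)<\eta$.
\end{prop}

The proof occupies the next three subsections. The constants
\[
R,\ \kappa,\ \lambda,\ c,\ r_0,\ r_1,\ \delta,\ \eps,\ N
\]
are chosen in this order, each depending only on $f$, $\eta$ and its predecessors. The last one, $N$, is a large integer. We write $\e(s)=e^{2\pi is}$.

\subsection{Fourier coefficients}
For $j\in\Z$ put
\[
F_j(x)=N^{-1/2}\int_0^Nf(sx)\,\e(-js/N)\,ds .
\]
By Parseval's identity, $\sum_j|F_j(x)|^2\le N$.

Let $\omega$ be a common modulus of continuity of the functions $f_x$, and let $u$ be the $N$-periodic extension of $f_x|_{[0,N)}$. For $\sigma=1/R$ we have $\int_0^N|u-u^\sigma|^2\le N\omega(\sigma)^2+\sigma$. Passing from $u$ to $u^\sigma$ multiplies the $j$-th coefficient by a number of modulus at most $RN/(\pi|j|)$. Consequently, for a large integer $R$,
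\[
\sum_{|j|>RN}|F_j(x)|^2\le4N\big(\omega(\sigma)^2+\sigma\big)\le\eta^2N/4
\]
for all $x$ and $N$. Put $J=[-RN,RN]\cap\Z$. Call $x$ \textbf{poor} if at most $\kappa N$ indices $j\in J$ satisfy $|F_j(x)|>\kappa$.

\begin{lem}\label{lem:poor}
If $\kappa\in(0,1)$ is small enough and $A$ is the set of poor points, then $\bar S(f,A,N,\eta)<e^{\eta N}$.
\end{lem}
\begin{proof}
Discard the coefficients outside $J$ and those of modulus at most $\kappa$. If $\kappa\sqrt{3R}\le\eta/8$, the $L^2$-error is at most $5\eta\sqrt N/8$. The remaining vector lies in the ball of radius $\sqrt N$ of a coordinate subspace of $\C^J$ of complex dimension $\lfloor\kappa N\rfloor$. Each such ball has an $\eta\sqrt N/8$-net with at most $(17/\eta)^{2\kappa N}$ points, and there are at most $(9R/\kappa)^{\kappa N}$ such subspaces. For small $\kappa$ the product is less than $e^{\eta N}$.

Take real parts of the resulting trigonometric polynomials and truncate them to $[0,1]$. We obtain words which approximate the functions $f_x$, $x\in A$, with $L^2$-error less than $\eta\sqrt N$, hence with $L^1$-error less than $\eta N$.
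\end{proof}

\subsection{Slowly rotating functions}
Let $\theta$ be the nearest point projection of $\C$ onto the closed unit disc. It is $1$-Lipschitz and commutes with rotations. Put $\lambda=\kappa^3/8$, $c=\kappa^2/4$, and
\[
A_j(x)=\frac1{\lambda N}\int_0^{\lambda N}\e(-jt/N)\,\theta(F_j(tx))\,dt .
\]
For $0\le t\le N$,
\[
\e(-jt/N)F_j(tx)-F_j(x)=N^{-1/2}\int_0^t\big(f_x(s+N)-f_x(s)\big)\e(-js/N)\,ds .
\]
The squared moduli of these numbers add up to at most $t$. By Jensen's inequality,
\begin{equation}\label{eq:AF}
\sum_j|A_j(x)-\theta(F_j(x))|^2\le\lambda N .
\end{equation}
Moreover,
\begin{equation}\label{eq:slow}
\e(-jt/N)A_j(tx)=\frac1{\lambda N}\int_t^{t+\lambda N}\e(-js/N)\,\theta(F_j(sx))\,ds .
\end{equation}
As a function of $t$, this is $C^1$, bounded by $1$, and has derivative at most $2/(\lambda N)$ in modulus.

Choose integers $r_0\ge64/(\lambda c)$ and $r_1\ge8Rr_0/\kappa$. Let $P$ be the set of pairs $p=(j,j')\in J^2$ with $r_0\le j'-j\le r_1$. Then $|P|\le3Rr_1N$. Define
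\[
a_p=A_{j'}\overline{A_j}.
\]

If $x$ is not poor, then $|a_p(x)|\ge c$ for some $p\in P$. Indeed, by \eqref{eq:AF}, more than $\kappa N/2$ indices $j\in J$ satisfy $|A_j(x)|\ge\kappa/2$. For $N\ge r_1$, split $J$ into at most $4RN/r_1$ intervals of at most $r_1$ integers each. One interval contains more than $r_0$ of these indices, and the two extreme ones form the required pair.

With $r=j'-j$, formula \eqref{eq:slow} gives
\[
a_p(tx)=\e(rt/N)\alpha(t),\qquad|\alpha|\le1,\qquad|\alpha'|\le\frac4{\lambda N}\le\frac{cr}{16N}.
\]
So the curve $t\mapsto a_p(tx)$ has speed at most $7r/N$. Its modulus changes by at most $c/8$ in time $2N/r$. While the modulus is at least $c/8$, the argument increases at a rate between $5r/N$ and $7r/N$.

Given points $\zeta_p$ in the annulus $c/4\le|\zeta|\le c/2$, put
\[
\Sigma_p=\{x:a_p(x)\in[1,\infty)\zeta_p\},\qquad
\Sigma_p^\circ=\{x:a_p(x)\in(1,\infty)\zeta_p\}.
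\]
The set $\Sigma_p$ is closed, and the description of the curve has three consequences.
\begin{enumerate}
\item[(a)] The orbit of a point which is not poor meets some $\Sigma_p^\circ$. For if $|a_p(x)|\ge c$, then within time $2N/r$ the curve makes a full turn at modulus at least $7c/8$.
\item[(b)] Distinct visits of an orbit to $\Sigma_p$ are more than $N/(2r_1)$ apart. So there are at most $2r_1+1$ of them in $[0,N]$.
\item[(c)] The set $(-2N,2N)\Sigma_p^\circ$ is open. For the curve crosses the open ray transversally, and the curves of nearby points must cross it at nearby times.
\end{enumerate}

\subsection{Selecting the cross-sections}
Fix $\delta>0$ with $4\delta(2r_1+1)<\eta$. Call $p$ a \textbf{tie} for $x$ if $a_p(tx)=\zeta_p$ for some $t\in[0,N]$.

\begin{lem}\label{lem:ties}
For all large $N$, the points $\zeta_p$ can be chosen so that no $x\in X$ has more than $2\delta N$ ties.
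\end{lem}
\begin{proof}
Take a small $\eps$ with $H(f,\eps)<\frac\delta6\log(1/\eps)$. For large $N$ there is a set $X'$ of at most $\eps^{-\delta N/2}$ points such that each $x$ admits $x'\in X'$ with $|f_x-f_{x'}|<2\eps$ on $[0,3N]$. For such a pair put $\Delta_j=\max_{0\le t\le N}|A_j(tx)-A_j(tx')|$. By \eqref{eq:slow} and Parseval's identity,
\[
\sum_j\Delta_j^2\le\frac1{\lambda N}\int_0^{2N}\sum_j|F_j(sx)-F_j(sx')|^2\,ds\le\frac{8\eps^2N}{\lambda}.
\]
Each $j$ occurs in at most $2r_1$ pairs, so $\sum_{(j,j')\in P}(\Delta_j+\Delta_{j'})^2\le32r_1\eps^2N/\lambda$. Put $\tau=\eps\sqrt{32r_1/(\lambda\delta)}$. For all but $\delta N$ pairs $p$, the curves $a_p(tx)$ and $a_p(tx')$ are then within $\tau$ of each other on $[0,N]$. Hence, if $x$ has more than $2\delta N$ ties, more than $\delta N$ of the points $\zeta_p$ lie within $\tau$ of the corresponding curves of $x'$.

Choose the $\zeta_p$ independently and uniformly in the annulus. Each curve has length at most $7r_1$. So, for $\tau\le1$, the point $\zeta_p$ lies within $\tau$ of a given curve with probability at most $C_1\tau$, where $C_1$ depends only on $c$ and $r_1$. When $C_1\tau<1$, the probability that some $x$ has more than $2\delta N$ ties is at most
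\[
\eps^{-\delta N/2}\,2^{3Rr_1N}(C_1\tau)^{\delta N}=(C_2\,\eps^{\delta/2})^N .
\]
Here $C_2$ depends on neither $\eps$ nor $N$. For small $\eps$ this is less than $1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:markers}]
Choose the $\zeta_p$ as in Lemma \ref{lem:ties}, order $P$ linearly, and put
\[
D_p=\Sigma_p\setminus\bigcup_{q<p}(-2N,2N)\Sigma_q^\circ,\qquad D=\bigcup_pD_p .
\]
By (c), $D$ is closed. If $x$ is not poor, then by (a) there is a least $p$ for which the orbit of $x$ meets $\Sigma_p^\circ$. That orbit meets $D_p$.

Suppose that $[0,N]x$ meets both $D_p$ and $D_q$, with $q<p$. The visit to $D_q$ cannot lie in $\Sigma_q^\circ$, so $q$ is a tie for $x$. Thus $[0,N]x$ meets at most $2\delta N+1$ of the sets $D_p$. Each visit lies in at most two unit intervals, so (b) gives
\[
\fr(D)\le\frac{2(2\delta N+1)(2r_1+1)}N<\eta
\]
for large $N$. Take an open $W\supset D$ with $\fr(W)<\eta$. The invariant set $Z(W)$ consists of poor points, so $\bar H(f,Z(W),\eta)<\eta$ by Lemma \ref{lem:poor}.
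\end{proof}

\subsection{Proof of Theorem \ref{B}}

\begin{proof}
(1)$\Rightarrow$(2). Fix $\delta>0$. The complement of the diagonal in $X\times X$ is Lindel\"of. Hence countably many factors $Y_1,Y_2,\dots$, each of entropy less than $\delta$, together separate all points. The joins $Y_1\vee\dots\vee Y_n$ have finite entropy, and $X$ is their inverse limit.

(2)$\Rightarrow$(3). Let $X=\varprojlim X_n$, with projections $\pi_n$ and metrics $d^n\le1$ on $X_n$. Choose $c_n\downarrow0$ with $\log(1/c_{n+1})\ge n\,\htop(X_n)$, and put
\[
d(x,x')=\max_nc_n\,d^n(\pi_nx,\pi_nx').
\]
At scale $2c_{n+1}$ only the first $n$ terms matter, and these define a metric on $X_n$. So $h_d(2c_{n+1})\le\htop(X_n)$, and $\mmdim(X,\R,d)=0$.

(3)$\Rightarrow$(4). We have $\mdim\le\mmdim=0$. If $f\in\F$ is $K$-Lipschitz, then $H(f,K\eps)\le h_d(\eps)$, so Proposition \ref{prop:markers} applies to $f$. Lipschitz functions are dense in $\F$, and EMP follows from \eqref{eq:perturb} for $\bar H$.

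(4)$\Rightarrow$(1) is Theorem \ref{thm:lower}.

For the last assertion we may assume $\htop(Y)<c<\htop(X)$. With $Y_n$ as above, the entropies of $Y\vee Y_1\vee\dots\vee Y_n$ increase to $\htop(X)$ in steps smaller than $\delta$. So some intermediate factor $Y'$ has entropy in $[c-\delta,c)$. Repeat this with $Y'$ in place of $Y$ and with $\delta\to0$. The inverse limit of the factors obtained has entropy $c$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Z}]
The suspension of $(X,T)$ under the roof function $1$ is an inverse limit of finite entropy flows, so Theorem \ref{B}(1) holds for it. A factor map of this flow onto $Y$ restricts to a factor map of $(X,T)$ onto a subsystem of the time-one map of $Y$. This gives the first claim. The second follows as in the last paragraph of the preceding proof.
\end{proof}

\section{SFBP and finite-dimensional flows}

\subsection{Cross-sections}
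A \textbf{closed cross-section} is a compact set $S$ such that $(t,y)\mapsto ty$ is injective on $[-\tau,\tau]\times S$ for some $\tau>0$. Its \textbf{flow interior} is $S\cap\operatorname{Int}([-\tau,\tau]S)$, and the rest of $S$ is its \textbf{flow boundary} $\partial^\R S$. Every point which is not fixed lies in the flow interior of a closed cross-section (\cite[p.~270]{Whi}). A fixed-point free flow has \textbf{SFBP} if, whenever $x$ is in the flow interior of a closed cross-section $S'$, it is in the flow interior of a closed $S\subset S'$ for which $\R\,\partial^\R S$ is null.

A factor map of flows $\pi:Y\to X$ is \textbf{strongly isomorphic} if the invariant set of points with more than one preimage is null. We use SFBP only through the following result (\cite[Proposition 2.2]{Bur}; see also \cite[Section 3]{DGL}).

\begin{thm}[Burguet]\label{thm:burguet}
A flow with SFBP has a strongly isomorphic extension which is a suspension flow over a zero-dimensional system. In particular, this extension is finite-dimensional.
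\end{thm}

\subsection{Markers in finite dimension}

\begin{prop}\label{prop:findim}
Every finite-dimensional flow has EMP.
\end{prop}
\begin{proof}
Let $\dim X=k$, $f\in\F$ and $\eta>0$. Take an integer $L>3(k+1)/\eta$ with $L\ge2$. The set
\[
P=\{x:tx=x\text{ for some }t\in[1,L]\}
\]
is closed and invariant, and contains all fixed points. Its orbits are circles or points, so it has entropy zero by the variational principle. Hence there are $N$ and an open $O\supset P$ with $\bar S(f,O,N,\eta)<e^{\eta N}$. It suffices to find an open $W$ with $\fr(W)<\eta$ which meets every orbit through $K=X\setminus O$, since then $Z(W)\subset O$.

Call an invariant $\sigma$-compact set $E$ \textbf{$j$-thin} if $\dim(E\cap S)\le j$ for every closed cross-section $S$. Thus $X$ is $k$-thin. We use the countable sum theorem and the separation theorem of dimension theory (\cite[Section 1.5]{Eng}).

If $A$ is a compact subset of a closed cross-section, $S'$ is another closed cross-section and $I$ is a short compact interval, then $IA\cap S'$ is homeomorphic to a subset of $A$. Indeed, the compact set $\{(t,a)\in I\times A:ta\in S'\}$ maps injectively into $A$ and bijectively onto $IA\cap S'$. By the sum theorem, $\R A$ is therefore $j$-thin whenever $A$ is a $\sigma$-compact subset of a closed cross-section with $\dim A\le j$.

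Let $E$ be $j$-thin, $j\ge0$. For $x\in K$, choose a closed cross-section $S$ with $x$ in its flow interior. By the separation theorem, $x$ has arbitrarily small relatively open neighborhoods $U\subset S$ with $\dim(E\cap\partial_SU)\le j-1$. If $U$ and $\tau$ are small, then $B=(-\tau,\tau)U$ is open, and $tB\cap B=\emptyset$ for $1\le t\le L$ because $x\notin P$. Cover $K$ by such sets $B_1,\dots,B_m$, arising from $U_i\subset S_i$, and put
\[
W'=\bigcup_{i}\Big(B_i\setminus[-L,L]\bigcup_{l<i}\overline{B_l}\Big),\qquad
E'=\R\bigcup_i(E\cap\partial_{S_i}U_i).
\]
The set $E'$ is $(j-1)$-thin, and is empty if $j=0$. The set $W'$ is open and satisfies $tW'\cap W'=\emptyset$ for $1\le t\le L$, so $\fr(W')\le3/L$.

Consider an orbit in $E$ which passes through $K$, and the least $i$ for which it meets $\overline{B_i}$. If it meets $B_i$, then it meets $W'$. Otherwise it meets $\partial_{S_i}U_i$, and so lies in $E'$.

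Apply this construction $k+1$ times, starting from $E=X$. The union $W$ of the resulting sets $W'$ meets every orbit through $K$, and $\fr(W)\le3(k+1)/L<\eta$.
\end{proof}

\subsection{Proof of Theorem \ref{A}}

\begin{proof}
In both cases there is a strongly isomorphic factor map $\pi:Y\to X$ with $\dim Y=k<\infty$: use Theorem \ref{thm:burguet} or the identity. Let $E\subset X$ be the invariant null set of points with several preimages. By Theorem \ref{B}, it is enough to show that $X$ has EMP and mean dimension zero.

\smallskip\noindent\textit{EMP.}
Given $f$ and $\eta$, apply Proposition \ref{prop:findim} to $f\circ\pi$ and $\eta/2$. This yields an open set $W_Y\subset Y$. The open set $W=X\setminus\pi(Y\setminus W_Y)$ satisfies $\pi^{-1}W\subset W_Y$, so $\fr(W)<\eta$. Put $A=\pi(Z(W_Y))$. Then $A\subset Z(W)\subset A\cup E$, and Lemma \ref{lem:carried} gives
\[
\bar H(f,Z(W),\eta)\le\bar H(f,A,\eta/2)=\bar H(f\circ\pi,Z(W_Y),\eta/2)<\eta .
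\]

\smallskip\noindent\textit{Mean dimension.}
Fix $\eps,L>0$. Take a closed cover of $Y$ of multiplicity at most $k+1$ whose images $D_1,\dots,D_m$ have $d_L$-diameter less than $\eps$. The points lying in more than $k+1$ of the $D_i$ form a closed subset of $E$. By Lemma \ref{lem:null}, it has capacity zero for the time-$L$ map. So we can enlarge the $D_i$ to open sets $U_i$ of $d_L$-diameter less than $\eps$ such that the set of points lying in more than $k+1$ of them has capacity less than $1/m$.

Let $\psi$ be a partition of unity subordinate to $(U_i)$, viewed as a map to the $(m-1)$-simplex. The map $x\mapsto(\psi((jL)x))_{0\le j<n}$ has fibers of $d_{nL}$-diameter less than $\eps$. For large $n$, its image lies in a union of faces of the product of simplices, each of dimension at most $kn+m\cdot n/m$. Therefore $\mdim(X,\R)\le(k+1)/L$. As $L$ is arbitrary, $\mdim(X,\R)=0$.
\end{proof}

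\section{Mean dimension zero without finite entropy approximations}\label{sec:example}

We construct a system as an intersection of systems $X_s$ whose $p$-periodic points have $\Z_p$-index proportional to $p$. We then show that such growth forces positive metric mean dimension. The topological input is the following form of the Borsuk--Ulam theorem (\cite{Dold}).

\begin{thm}[Dold]\label{thm:dold}
Let $\Z_p$ act freely on the sphere $S^m$, and freely and simplicially on a finite complex $K$. If there is an equivariant continuous map $S^m\to K$, then $\dim K\ge m$.
\end{thm}

\subsection{The construction}
Fix an integer $M\ge4C$ and put $k_q=24M\cdot2^q$ for $q\ge1$. Let
\[
\Omega=\prod_{q\ge1}\big([0,1]^{k_q}\times[0,1]^{\Lambda_q}\big)^{\Z},
\]
with the shift $T$, and write its points as $\omega=(y^q_i,z^q_i)_{q\ge1,\,i\in\Z}$. The finite sets $\Lambda_q$ are defined recursively: $\Lambda_q$ indexes the scalar coordinates of the vectors
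\[
y^r_i\ \ (r\le q),\qquad z^r_i\ \ (r<q),\qquad0\le i<qk_q .
\]
Let $\Pi_q:\Omega\to[0,1]^{\Lambda_q}$ be the projection onto these coordinates. Let $K_q\subset[0,1]^{\Lambda_q}$ consist of the vectors with at most $k_q$ coordinates outside $\frac1q\Z$. It is a compact polyhedron of dimension at most $k_q$. Consider the closed invariant conditions
\begin{enumerate}
\item[$(A_q)$] $\|y^q_{i+q}-y^q_i\|_\infty=1$ for all $i\in\Z$;
\item[$(B_q)$] $z^q_i\in K_q$ and $\|z^q_i-\Pi_q(T^i\omega)\|_\infty\le1/q$ for all $i\in\Z$.
\end{enumerate}
Conditions like $(A_q)$ appear in \cite{TTY,Shi}. Let $X_s$ be the set of points satisfying $(A_q)$ and $(B_q)$ for all $q\le s$, and put $X=\bigcap_sX_s$. We will see below that $X$ is nonempty.

\begin{lem}\label{lem:mdimzero}
The system $(X,T)$ is aperiodic and $\mdim(X,T)=0$.
\end{lem}
\begin{proof}
Condition $(A_q)$ excludes points of period $q$. By $(B_q)$, the map $X\to K_q$, $\omega\mapsto z^q_0$, determines $\Pi_q(\omega)$ up to $2/q$. Given $\eps$, there is thus $b=b(\eps)$ such that, for all large $q$, two points in the same fiber stay $\eps/2$-close at the times $b\le i<qk_q-b$. So $\Widim_\eps(X,d_{qk_q-2b})\le k_q$. Let $q\to\infty$.
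\end{proof}

\subsection{Spheres of periodic points}
For a prime $p$, let $n=Mp$, let $S$ be the unit sphere of $\C^n$, and let $\Z_p$ act on $S$ by $Ta=\e(1/p)a$.

\begin{lem}\label{lem:sphere}
Fix $s$. For every sufficiently large prime $p$ there are an equivariant continuous map $\omega:S\to\Omega$ and an open set $U\subset S$ such that
\begin{enumerate}
\item every orbit has at most $p/2$ points in $U$;
\item $\omega(a)\in X_s$ whenever the orbit of $a$ misses $U$.
\end{enumerate}
\end{lem}
\begin{proof}
We define functions $y^q,z^q$ on $S$, and let $\omega(a)$ have coordinates $y^q(T^ia)$ and $z^q(T^ia)$. For $q>s$ these functions are zero. Let $q\le s<p$.

\smallskip\noindent\textit{The function $y^q$.}
Put $m=\lceil n/k_q\rceil$, so that $m\le p/48+1$. Divide the coordinates of $a$ into $k_q$ groups of size $m$, padding with zeros. For $1\le j\le m$, choose $1\le c_j<p$ with
\[
c_jq\equiv\tfrac{p-1}2+j\pmod p .
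\]
If the $l$-th group is $(b_1,\dots,b_m)$, put $g_l(a)=\operatorname{Re}\sum_jb_j^{c_j}$. Then
\[
g_l(T^{qi}a)=(-1)^iP(i),\qquad
P(t)=\operatorname{Re}\sum_{j=1}^mb_j^{c_j}\,\e\big((j-\tfrac12)t/p\big).
\]
Some group is nonzero. For that group, $P(t)\,\e((m-\frac12)t/p)$ is a nonzero polynomial in $\e(t/p)$ of degree less than $2m$. So $P$ has a zero in at most $4m$ of the intervals $[i,i+1]$, $0\le i<p$.

It follows that $\gamma(a)=\min_lg_l(a)g_l(T^qa)$ is negative at all but $4m$ points of each orbit. By compactness, there is $\tau>0$ such that $\gamma\le-\tau$ at all but $4m$ points of each orbit. Since $|g_l|\le m$, at such a point some pair $g_l(a),g_l(T^qa)$ has opposite signs and moduli at least $\tau/m$. Let the $l$-th coordinate of $y^q$ be $\frac12+mg_l/\tau$, truncated to $[0,1]$. The open set
\[
U_q=\{a:\|y^q(T^qa)-y^q(a)\|_\infty<1\}
\]
then contains at most $4m\le4n/k_q+4$ points of each orbit.

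\smallskip\noindent\textit{The function $z^q$.}
We proceed by induction on $q$, so that the map $\Pi=\Pi_q\circ\omega$ is already defined. The quotient $S/\Z_p$ is a manifold of dimension $2n-1$. Lifting a fine cover of it gives a cover $\mathcal V$ of $S$ as in Lemma \ref{lem:round}, with $k=2n-1$, on whose members each coordinate $\Pi_\lambda$ varies by at most $1/(2q)$. Choose $v_{\lambda,V}\in\frac1q\Z\cap[0,1]$ within $1/q$ of $\Pi_\lambda$ throughout $V$, and put
\[
z^q_\lambda=\sum_V\phi^\lambda_V\,v_{\lambda,V}\qquad(\lambda\in\Lambda_q).
\]
Then $\|z^q-\Pi\|_\infty\le1/q$. By Lemma \ref{lem:round}, the vectors $z^q(T^ia)$, $0\le i<p$, have altogether fewer than $2n$ coordinates outside $\frac1q\Z$. So the open set
\[
U_q'=\{a:z^q(a)\notin K_q\}
\]
contains at most $2n/k_q$ points of each orbit.

\smallskip
Let $U=\bigcup_{q\le s}(U_q\cup U_q')$. Property (2) is clear. Each orbit has at most $6n\sum_q1/k_q+4s=p/4+4s$ points in $U$, which gives (1) for large $p$.
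\end{proof}

\subsection{Proof of Theorem \ref{C}}

\begin{proof}
In the setting of Lemma \ref{lem:sphere}, let $E$ be the closed invariant set of points whose orbits miss $U$, and let $\psi(a)=\dist(a,S\setminus U)$. If $E$ were empty, normalizing the vector $(\psi(T^ia))_{i\in\Z_p}$ would map $S$ equivariantly to a skeleton of dimension less than $p/2$ of the simplex with vertex set $\Z_p$. The action on this skeleton is free, contradicting Theorem \ref{thm:dold}. So every $X_s$ is nonempty, and hence so is $X$.

Let $\pi:X\to Y$ be a factor map onto a fixed-point free system. Suppose that $\mmdim(Y,T,d)<\delta<\infty$. We show that $\delta\ge M/4$.

\smallskip\noindent\textit{Step 1: passing to $X_s$.}
Since $\min_yd(y,Ty)>0$, large multiples of the distances to the points of a fine finite net define a Lipschitz map $f:Y\to\R^D$ with
\begin{equation}\label{eq:moves}
\|f(Ty)-f(y)\|_2>2\sqrt D\qquad(y\in Y).
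\end{equation}
Extend $f\circ\pi$ continuously to $\Omega$, and call the extension $f$ as well.

Fix $\delta'$ with $\mmdim(Y,T,d)<\delta'<\delta$. There are arbitrarily small $\eps$ such that, for some $N$, the blocks $(f(T^i\omega))_{0\le i<N}$, $\omega\in X$, are covered by at most $\eps^{-\delta'N}$ open balls of radius $\eps$ in the maximum norm. Fix such an $\eps$, so small that $\tau=\eps\sqrt{D/\delta}$ satisfies
\[
4\tau<1,\qquad2^D(16D\eps/\delta)^\delta<1 .
\]
Both the covering property and \eqref{eq:moves} are open conditions on $\omega$, so they hold on $X_s$ for some $s$. For every large prime $p$, the blocks of length $p$ arising from $X_s$ are then covered by at most $\eps^{-\delta p}$ balls of radius $\eps$. Take $S$, $\omega$, $U$ and $E$ for this $s$ and such a $p$.

\smallskip\noindent\textit{Step 2: random thresholds.}
For $\nu=(j,l)$ with $1\le j<p$ and $1\le l\le D$, define
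\[
F_\nu(a)=p^{-1/2}\sum_{i=0}^{p-1}f_l(T^i\omega(a))\,\e(-ij/p)\qquad(a\in S).
\]
Then $F_\nu(Ta)=\e(j/p)F_\nu(a)$. For $a\in E$, Parseval's identity and \eqref{eq:moves} give $\sum_\nu|F_\nu(a)|^2>Dp$. Hence $|F_\nu(a)|>1$ for some $\nu$.

We claim that there are $\xi_\nu\in[\frac12,1]$ such that each $a\in E$ satisfies $|F_\nu(a)|=\xi_\nu$ for at most $3\delta p$ indices $\nu$. Let $v$ be the center of a ball containing the block of $\omega(a)$, and let $\hat v_\nu$ be its Fourier coefficients. Then $\sum_\nu|F_\nu(a)-\hat v_\nu|^2\le Dp\eps^2$. So $|F_\nu(a)-\hat v_\nu|\le\tau$ for all but $\delta p$ indices. If the claim fails at $a$, then $\xi_\nu$ is within $\tau$ of $|\hat v_\nu|$ for more than $2\delta p$ indices. For independent uniform $\xi_\nu$, the probability that this happens for some center is at most
\[
\eps^{-\delta p}\,2^{Dp}(4\tau)^{2\delta p}=\big(2^D(16D\eps/\delta)^\delta\big)^p<1 .
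\]
This proves the claim.

\smallskip\noindent\textit{Step 3: an equivariant map.}
Order the indices linearly and put
\[
E_\nu=\{a\in E:\ |F_\nu(a)|\ge\xi_\nu,\ \ |F_\mu(a)|\le\xi_\mu\text{ for all }\mu<\nu\}.
\]
These closed invariant sets cover $E$. If $a\in E_\mu\cap E_\nu$ with $\mu<\nu$, then $|F_\mu(a)|=\xi_\mu$. So the cover has multiplicity at most $3\delta p+1$.

Put $\phi_\nu(a)=(\beta-\dist(a,E_\nu))^+$, with $\phi_\nu=0$ if $E_\nu$ is empty. These functions are invariant. For small $\beta>0$, at most $3\delta p+1$ of them are nonzero at any point of $S$. The map
\[
a\longmapsto\Big(\big(\phi_\nu(a)F_\nu(a)\big)_\nu,\ \big(\psi(T^ia)\big)_{i\in\Z_p}\Big)
\]
is equivariant. It vanishes nowhere: the first part is nonzero on $E$, and the second is nonzero off $E$.

After normalization, it takes values in the join of $D(p-1)$ circles, triangulated as $p$-gons, and the simplex with vertex set $\Z_p$. Its image lies in the subcomplex $K$ of points involving at most $3\delta p+1$ circles and at most $p/2$ vertices of the simplex. The action on $K$ has no fixed point, so it is free, as $p$ is prime. Theorem \ref{thm:dold} gives
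\[
2Mp-1\le\dim K\le2(3\delta p+1)+p/2-1 .
\]
Letting $p\to\infty$, we obtain $\delta\ge(2M-\frac12)/6\ge M/4$. Thus $\mmdim(Y,T,d)\ge C$. Together with Lemma \ref{lem:mdimzero}, this proves the first assertion.

\smallskip\noindent\textit{Step 4: inverse limits.}
Suppose that $X=\varprojlim Y_m$, with projections $\pi_m$. The compact sets $\{x:\pi_mx=\pi_mTx\}$ decrease to the empty set. So some $Y_m$ is fixed-point free. It has positive metric mean dimension, hence infinite entropy.

The suspension of $X$ under the roof function $1$ is aperiodic. It is the union of two open sets, each the product of $X$ with an interval. Taking products of fine covers of $(X,d_{L+2})$ with fine covers of the intervals multiplies the multiplicity by at most $4$. So the suspension has mean dimension zero. Its time-one map contains $(X,T)$, and therefore it is not an inverse limit of finite entropy flows.
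\end{proof}

\begin{rem}
Take the disjoint union of these systems for $C=1,2,\dots$ and compactify it by one fixed point. The resulting system has mean dimension zero and infinite lower metric mean dimension for every compatible metric.
\end{rem}

\begin{rem}
For irrational $\tau$, the time-$\tau$ map of the suspension in Theorem \ref{C} has mean dimension zero and factors onto an irrational rotation. By \cite{L99}, it has SBP and is an inverse limit of finite entropy systems. So small entropy factors of a time-discretization do not in general yield small entropy factors of the flow.
\end{rem}

We have not settled the remaining question of \cite{DGL}, namely whether SBP for all nonzero time-discretizations implies SFBP. Theorem \ref{C} also says nothing about factors with fixed points, which suggests the following.

\begin{ques}
Is there a nontrivial system of mean dimension zero all of whose nontrivial factors have infinite entropy?
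\end{ques}

\end{document}
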